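\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{algorithm,algpseudocode}
\usepackage[margin=0.9in]{geometry}
\usepackage{hyperref}
\allowdisplaybreaks

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\Ab}{\mathbf{A}}\newcommand{\Bb}{\mathbf{B}}\newcommand{\Gb}{\mathbf{G}}
\newcommand{\Hb}{\mathbf{H}}\newcommand{\Ib}{\mathbf{I}}\newcommand{\Pb}{\mathbf{P}}
\newcommand{\Vb}{\mathbf{V}}\newcommand{\Yb}{\mathbf{Y}}
\newcommand{\ab}{\mathbf{a}}\newcommand{\bb}{\mathbf{b}}\newcommand{\cb}{\mathbf{c}}
\newcommand{\eb}{\mathbf{e}}\newcommand{\fb}{\mathbf{f}}\newcommand{\gb}{\mathbf{g}}
\newcommand{\hb}{\mathbf{h}}\newcommand{\rb}{\mathbf{r}}\newcommand{\sbb}{\mathbf{s}}
\newcommand{\ub}{\mathbf{u}}\newcommand{\vb}{\mathbf{v}}\newcommand{\xb}{\mathbf{x}}
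\newcommand{\yb}{\mathbf{y}}\newcommand{\zb}{\mathbf{z}}
\newcommand{\thb}{\boldsymbol{\theta}}\newcommand{\xib}{\boldsymbol{\xi}}
\newcommand{\zbar}{\bar{\mathbf{z}}}\newcommand{\zhat}{\hat{\mathbf{z}}}
\newcommand{\gt}{\tilde{\mathbf{g}}}
\newcommand{\one}{\mathbf{1}}\newcommand{\zero}{\mathbf{0}}\newcommand{\ts}{{\mathsf{T}}}
\newcommand{\Acal}{\mathcal{A}}\newcommand{\Ccal}{\mathcal{C}}\newcommand{\Dcal}{\mathcal{D}}
\newcommand{\Ecal}{\mathcal{E}}\newcommand{\Fcal}{\mathcal{F}}\newcommand{\Ical}{\mathcal{I}}
\newcommand{\Lcal}{\mathcal{L}}\newcommand{\Scal}{\mathcal{S}}\newcommand{\Zcal}{\mathcal{Z}}
\newcommand{\Ocal}{\mathcal{O}}\newcommand{\Ot}{\widetilde{\mathcal{O}}}
\newcommand{\cle}{\trianglelefteq}\newcommand{\OPT}{\mathrm{OPT}}
\DeclareMathOperator{\nnz}{nnz}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diag}{diag}

\title{Solving Wide Sparse Linear Programs Faster than $\sqrt{m}\cdot\nnz(\Ab)$\\
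using Sketching and Sampling}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Many applications of linear programming (LP) lead to a sparse constraint matrix
$\Ab\in\mathbb{R}^{m\times n}$ with far more columns than rows. On such inputs, Interior Point
Methods (IPMs) spend most of their time reading $\Ab$. The sketching-based infeasible IPM of
Chowdhury, London, Avron, and Drineas reads it $\Ot(n^2)$ times per digit of accuracy. The best
known bounds on the time per digit are $\Ot(\sqrt m\,\nnz(\Ab)+m^{2.5})$, due to Lee and Sidford,
and $\Ot(nm+m^{2.5})$, due to van den Brand et al. In this paper, we give a randomized IPM that
needs no feasible starting point, reduces the optimality gap by a constant factor in every
iteration, and runs in $\Ot(m^{2/5}\nnz(\Ab)+m^{15})$ time per iteration. This improves on both
bounds by a power of $m$ for all sufficiently wide and sparse matrices. The search direction is an
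average of the iterates of a multiplicative weights solver that sees only samples of the columns.
Sketches of the columns tell us which of the unseen constraints could be badly violated.
\end{abstract}

\section{Introduction}\label{sec:intro}

Linear programming (LP) is a basic primitive of optimization and data analysis. Several of its
uses, including basis pursuit, $\ell_1$-regularized SVMs, and $\ell_\infty$ regression, give rise
to instances in which one dimension dwarfs the other. We consider the primal problem
\begin{equation}\label{eq:primal}
\min\ \cb^\ts\xb\quad\text{subject to}\quad \Ab\xb=\bb,\ \ \xb\ge\zero,
\end{equation}
with $\Ab\in\mathbb{R}^{m\times n}$, together with its dual
\begin{equation}\label{eq:dual}
\max\ \bb^\ts\yb\quad\text{subject to}\quad \Ab^\ts\yb+\sbb=\cb,\ \ \sbb\ge\zero.
\end{equation}
Our interest is in the wide case $m\ll n$. We write $\nnz(\Ab)$ for the number of non-zero entries
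of $\Ab$, and assume throughout that $2\le m\le n\le\nnz(\Ab)$.

A path-following Interior Point Method (IPM) obtains each search direction from a linear system
with matrix $\Ab\mathbf{D}^2\Ab^\ts$, where $\mathbf{D}$ is diagonal. Chowdhury, London, Avron, and
Drineas~\cite{CLAD20} solved these systems approximately, with a preconditioner from Randomized
Linear Algebra (RLA). Their main theorem states that the resulting long-step infeasible IPM
converges, with probability at least $0.9$, in $\Ocal(n^2\log(1/\epsilon))$ iterations. Each
iteration costs $\Ocal((\nnz(\Ab)+m^3)\log n)$, which for wide matrices is little more than the cost
of reading the input. What remains to be reduced is the number of times the input is read. Up to
logarithmic factors, the best known bounds on the total time are
\begin{equation}\label{eq:known}
\sqrt m\,\nnz(\Ab)+m^{2.5}\qquad\text{and}\qquad nm+m^{2.5},
\end{equation}
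proved in~\cite{LS15} and~\cite{BLL21} respectively. The second is nearly linear for wide dense
matrices. For general sparse matrices the first has, to our knowledge, stood since 2015. Its factor
$\sqrt m$ is the iteration count of path following with a barrier of nearly optimal parameter.

In this paper, we lower this factor to $m^{2/5}$, at the price of a larger additive polynomial in
$m$. We do so by replacing the Newton direction with a direction that is more expensive to compute,
but along which a step of length $1/2$ can always be taken.

\subsection{Our contributions}\label{sec:contrib}

We work with the $n$ inequality constraints of the dual problem. Along with a strictly interior
iterate, we maintain a matrix $\Bb$ made of $\Ot(m)$ rescaled constraints, which serves as a
preconditioner. In the coordinates given by $\Bb$, every feasible point with a good objective value
becomes a non-negative vector $\ub$. The $i$-th constraint, divided by its current slack, has a
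gradient $\hb_i$ in these coordinates, and
\begin{equation}\label{eq:informal}
\|\ub\|_1=\Ot(m),\qquad \|\hb_i\|_2\le1,\qquad
\sum_{i=1}^n p_i\hb_i\hb_i^\ts\preccurlyeq\frac1m\Ib .
\end{equation}
Here $p_i$ is the fraction of the input occupied by the $i$-th constraint.

Our first contribution is an inner solver that produces both the search direction and the next
preconditioner (Section~\ref{sec:solver}). It makes polynomially many small multiplicative updates
to $\ub$, based on random samples of the constraints and on a short watch list. The direction points
to the average of certain recorded iterates. We split these iterates into $K$ consecutive groups,
and test the average of each group against the whole input. A constraint that fails a test joins
the watch list and never fails again. Thus, if no recorded iterate violates a constraint by more
than $K$ times its slack, the overall average violates none by more than its slack, and a half step
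is safe.

Our second contribution is a way to keep all violations below $K=\Ot(m^{2/5})$ in time
$\Ot(m^{2/5}\nnz(\Ab))$ (Section~\ref{sec:monitor}). The solver is designed so that its trajectory
splits into few pieces of small Hellinger diameter. Inside one piece, a constraint can change by $K$
for only two reasons. Either $\hb_i$ has substantial mass on coordinates where $\ub$ was already
large, or $\hb_i$ has a large entry in a coordinate where $\ub$ has just jumped. By
eqn.~\eqref{eq:informal}, few constraints are of either kind. We find those of the first kind by
random projections, and those of the second kind in an index of the large entries of the $\hb_i$.
The index is built by sketching, without forming the dense vectors $\hb_i$. Together, the two
components give the following theorem.

\begin{theorem}\label{thm:main}
Let $0<\epsilon\le1$ and $R\ge1$ be given. Assume that all entries of $\Ab,\bb,\cb$ are at most $R$
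in absolute value, and that eqns.~\eqref{eq:primal} and~\eqref{eq:dual} have optimal solutions, of
value $\OPT$, with $\|\xb^*\|_1\le R$ and $\|\yb^*\|_\infty\le R$. Let $L=\log(nR/\epsilon)$. Then,
with probability at least $0.9$, Algorithm~\ref{alg:ipm} (Section~\ref{sec:ipm}) returns
$(\xb,\yb,\sbb)$ with $\xb,\sbb\ge\zero$,
\[
\|\Ab\xb-\bb\|_2\le\epsilon,\quad \|\Ab^\ts\yb+\sbb-\cb\|_2\le\epsilon,\quad
\xb^\ts\sbb\le\epsilon,\quad \cb^\ts\xb-\epsilon\le\OPT\le\bb^\ts\yb+\epsilon,
\]
after $\Ocal(L)$ iterations, each of which takes time
\[
\Ot\big(m^{2/5}\nnz(\Ab)+m^{15}\big).
\]
Here $\Ot$ hides a fixed power of $\log(nL)$.
\end{theorem}

Neither a feasible starting point nor a rank assumption is needed. The bound $R$ takes the place of
the assumption in~\cite{CLAD20} that the starting point dominates an optimal solution. As in that
paper, time means the number of operations on real numbers. We count square roots, exponentials,
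logarithms, and random draws as single operations, and do not analyze bit complexity.

For $n\ge m^{15}$ the total time is $\Ot(m^{2/5}\nnz(\Ab)L)$. Up to logarithmic factors, this is
smaller than the first bound of eqn.~\eqref{eq:known} by a factor of $m^{1/10}$. It is also smaller
than the second whenever the columns have fewer than $m^{3/5}$ non-zero entries on average. For
denser or less wide matrices, eqn.~\eqref{eq:known} can be better. We have not optimized the
exponent $15$, and the result is a theoretical one.

\subsection{Comparison with Related Work}\label{sec:related}

We restrict the discussion to bounds for wide LPs and to the sources of our techniques.

The analysis of~\cite{CLAD20} was later extended to feasible long-step methods, with
$\Ocal(n\log(1/\epsilon))$ iterations~\cite{CDLAD22}, and to inexact predictor-corrector methods,
with $\Ocal(\sqrt n\log(1/\epsilon))$ iterations~\cite{DCAD22}. With exact solves, the self-dual
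embedding of~\cite{YTM94} attains the factor $\sqrt n$ without a feasible start. All of these
counts grow polynomially with $n$. Theorem~\ref{thm:main} concerns a different algorithm, and says
nothing new about the iteration counts of these methods.

The results closest to ours are those of eqn.~\eqref{eq:known}. Lee and Sidford~\cite{LS14,LS15}
reduced the number of Newton steps to $\Ot(\sqrt m)$ per digit. The algorithms
of~\cite{BLSS20,BLL21} implement such steps with heavy-hitter sketches, which compress the long
dimension of $\Ab$ in order to find the slacks that change. Our heavy-hitter sketch compresses the
short dimension instead, and finds the coordinates on which each constraint depends strongly.
Nearly linear time is known for wide instances with two non-zero entries per column;
see~\cite{JLSZ26} and the references there. A recent preprint~\cite{SP26} reports a strongly
polynomial algorithm with $\Ocal(nm^2+m^{50})$ operations. That bound is for exact solutions and
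does not involve $L$, but its leading term is larger than ours when $L$ is polylogarithmic.

Sampling constraints and keeping the few violated ones is Clarkson's idea~\cite{Cla95}; his
algorithms read the input $\Ot(m)$ times. Objois and Vladu~\cite{OV26}, building on
Assadi~\cite{Ass24}, average solutions of sampled LPs such that each constraint is rarely violated.
Their number of passes is linear in the largest possible violation and in $1/\epsilon$. Our group
tests use the same averaging principle. Balancing the size of violations against a potential is
the width reduction of~\cite{CKMST11}, and movement bounds play a related role
in~\cite{CJJS21,KOS26}. For $\ell_\infty$ regression, \cite{JLS22} obtained
$\Ot(m^{1/3}\epsilon^{-2/3})$ linear system solves. The dependence on $1/\epsilon$ in these
approximation results is polynomial.

Several other ingredients are borrowed. The outer loop is a method of centers with a heavily
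weighted objective constraint, as in~\cite{Ren88}. The inner update is unnormalized exponentiated
gradient~\cite{KW97}. We count corrections through the growth of a determinant, as is done in
cutting plane and rescaling methods~\cite{Vai96,HR17,DVZ20}. The normalization and resampling of
the rows of $\Bb$ follow $\ell_1$ Lewis weight sampling~\cite{CP15} and its online
version~\cite{WY23}.

\section{Notation and Background}\label{sec:background}

Bold capital letters are matrices, bold lower-case letters are vectors, and $[n]=\{1,\dots,n\}$.
The Loewner order is written $\preccurlyeq$, and $\|\ab\|_\Hb=(\ab^\ts\Hb\ab)^{1/2}$. Square roots
and exponentials of vectors are taken entrywise. The Hellinger distance between non-negative
vectors is $\dist(\ub,\vb)=\|\sqrt\ub-\sqrt\vb\|_2$.

\medskip\noindent\textbf{The penalized dual.}
Let $d=m+2$ and $t_0=4d^2R^2$. We relax the dual constraints to $\Ab^\ts\yb\le\cb+t\one$ and
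maximize $\bb^\ts\yb-2Rt$. Write $\zb=(\yb,t,1)\in\mathbb{R}^d$, let $\eb$ be the last standard
basis vector, and let $\Ab_i$ be the $i$-th column of $\Ab$. The objective vector and the
\emph{ordinary} constraint vectors are
\[
\fb=(\bb,-2R,0),\qquad \ab_i=(-\Ab_i,1,c_i)\quad(i\in[n]).
\]
There are also $2m+4$ \emph{auxiliary} vectors $\ab_i$, indexed by a set $\Acal$ that contains $0$.
They are the coefficient vectors of $2R\pm y_j$ for $j\in[m]$, of $t$, and of $2t_0-t$, the vector
$\eb$, and
\[
\ab_0=\fb-\gamma\eb .
\]
The number $\gamma$ is the current \emph{level}. Let $\Ical=[n]\cup\Acal$. A point $\zb$ is
\emph{feasible} if $\eb^\ts\zb=1$ and $\ab_i^\ts\zb\ge0$ for all $i\in\Ical$. We set
$\nu=\sum_{i\in[n]}\nnz(\ab_i)\le3\nnz(\Ab)$ and $p_i=\nnz(\ab_i)/\nu$. For $\Ccal\subseteq[n]$ let
$p(\Ccal)=\sum_{i\in\Ccal}p_i$. Evaluating the constraints in $\Ccal$ at one point takes time
$\Ocal(p(\Ccal)\nu)$.

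We write $\vb\cle\vb'$ if $\vb'-\vb$ is a non-negative combination of the $\ab_i$, $i\in\Ical$, and
call the coefficients a \emph{certificate}. This relation implies $\vb^\ts\zb\le\vb'^\ts\zb$ for
every feasible $\zb$. It survives an increase of the level, because
$\fb-\gamma'\eb=\ab_0+(\gamma-\gamma')\eb$. All such relations below come from explicit non-negative
combinations, so the algorithm can carry their certificates along. The last certificate will supply
the primal solution.

\medskip\noindent\textbf{Parameters.}
Let $\delta\le0.1$ be the failure probability allowed in one outer iteration, and let
$\Lambda=\lceil C_0\log(n/\delta)\rceil$ for a large absolute constant $C_0$. Define
\begin{equation}\label{eq:params}
W=d\Lambda,\quad \Gamma=d\Lambda^3,\quad U=d\Lambda^5,\quad \eta=\Lambda^3,\quad
M=\lceil U^{1/5}\rceil,\quad K=7M^2 .
\end{equation}
Let $T$ be the least multiple of $K$ with $T\ge WU^3$, and set
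\[
\Delta=W/T,\qquad q=\Lambda dT^2,\qquad D_\ell=M^{(3-\ell)/2}\quad(\ell=0,\dots,4).
\]
From now on $\Ot$ hides powers of $\Lambda$. Thus $M=\Ot(d^{1/5})$, $T=\Ot(d^4)$, and $q=\Ot(d^9)$.
For $C_0$ large enough,
\begin{equation}\label{eq:slack}
\Lambda\ge\max\{644,\ 8\log U\},\qquad \Gamma(1+\log U)\le\eta W,\qquad \eta\Delta U\Gamma^2\le1 .
\end{equation}
An event holds \emph{with high probability} (w.h.p.) if, conditioned on the past, it fails with
probability at most $(n\Lambda)^{\Ocal(1)}e^{-\Omega(\Lambda)}$. One outer iteration involves
$(n\Lambda)^{\Ocal(1)}$ such events. For $C_0$ large enough, they all hold with probability at least
$1-\delta$.

The outer loop maintains the following invariant.

\begin{definition}\label{def:state}
A \emph{state} $(\zbar,\gamma,\Bb)$ consists of a level $\gamma$, a feasible point $\zbar$ with
positive slacks $\bar s_i=\ab_i^\ts\zbar$ for all $i\in\Ical$, and a matrix
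$\Bb\in\mathbb{R}^{N\times d}$ of rank $d$ with $N\le\Gamma$. Each row of $\Bb$ is a positive
multiple of some $\ab_i$, or of $\fb-\gamma'\eb$ for some $\gamma'\le\gamma$. Let $\Gb=\Bb^\ts\Bb$.
The state is \emph{centered} if
\begin{align}
\Bb^\ts\one&\cle\Gamma\eb\quad\text{with a known certificate},\label{eq:C1}\\
\|\ab_i\|_{\Gb^{-1}}&\le\bar s_i\quad\text{for all }i\in\Ical,\label{eq:C2}\\
\sum_{i\in[n]}p_i\,\ab_i\ab_i^\ts/\bar s_i^2&\preccurlyeq\Gb/d.\label{eq:C3}
\end{align}
\end{definition}

\noindent\textbf{Tools from RLA.}
We use three standard tail bounds for independent random variables~\cite{BLM13,Tro12}.
\begin{itemize}
\item (Hoeffding) The mean of $q$ variables in $[-1,1]$ deviates from its expectation by more than
$\beta$ with probability at most $2e^{-q\beta^2/2}$.
\item (Bernstein) If $|X_k|\le1$ and $\sum_k\mathbb{E}X_k^2\le\lambda$, then
$\sum_k(X_k-\mathbb{E}X_k)>\lambda$ with probability at most $e^{-\lambda/4}$.
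\item (Matrix Chernoff) If $\zero\preccurlyeq\mathbf{X}_k\preccurlyeq\Ib_d$ and
$\sum_k\mathbb{E}\mathbf{X}_k=\lambda\Ib_d$, then $\sum_k\mathbf{X}_k\succcurlyeq\frac\lambda2\Ib_d$
with probability at least $1-de^{-\lambda/8}$.
\end{itemize}
We also use the Johnson--Lindenstrauss lemma. Let $\Yb$ have $d$ columns, and let $\boldsymbol\Pi$
have $\Lambda$ rows of fresh independent $\mathcal N(0,1/\Lambda)$ entries. Then w.h.p.
\begin{equation}\label{eq:JL}
\tfrac12\|\Yb\ab_i\|_2^2\le\|\boldsymbol\Pi\Yb\ab_i\|_2^2\le\tfrac32\|\Yb\ab_i\|_2^2
\qquad\text{for all }i\in[n].
\end{equation}
Once $\boldsymbol\Pi\Yb$ is formed, each estimate costs $\Ot(\nnz(\ab_i))$. The last tool is a
well-known heavy-hitter sketch~\cite{CCF04,CM05}, whose short proof is recalled in
Appendix~\ref{app:hh}.

\begin{lemma}\label{lem:hh}
Let $N\le\Gamma$. There are a random matrix $\boldsymbol\Phi$ with $\Ot(M^2)$ rows and $N$ columns,
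and a decoder running in time $\Ot(M^2)$, with the following property. For any fixed $\hb$ with
$\|\hb\|_2\le1$, w.h.p.\ the decoder maps $\boldsymbol\Phi\hb$ to a set that contains every $j$ with
$|h_j|\ge1/M$ and no $j$ with $|h_j|<1/(2M)$.
\end{lemma}

\section{Multiplicative Weights Solver}\label{sec:solver}

In this section, we fix a centered state and describe the inner solver. We begin with the change of
coordinates behind eqn.~\eqref{eq:informal}. Let $\Vb$ consist of the first $d-1$ columns of
$\Ib_d$, and define
\[
\Pb=\Vb(\Bb\Vb)^\dagger,\qquad \zb(\ub)=\zbar+\Pb(\ub-\Bb\zbar),\qquad
\hb_i=\Pb^\ts\ab_i/\bar s_i .
\]
We have $\eb^\ts\zb(\ub)=1$ for all $\ub\in\mathbb{R}^N$. Since $\Pb\Bb\Vb=\Vb$, we also have
$\zb(\Bb\zb')=\zb'$ whenever $\eb^\ts\zb'=1$. The matrix $\Bb\Pb$ is an orthogonal projector, so
$\Pb^\ts\Gb\Pb\preccurlyeq\Ib$ and hence $\|\Pb^\ts\ab\|_2\le\|\ab\|_{\Gb^{-1}}$ for all $\ab$.
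Eqns.~\eqref{eq:C2} and~\eqref{eq:C3} now give
\begin{equation}\label{eq:h}
\|\hb_i\|_2\le1\quad(i\in[n]),\qquad\qquad \sum_{i\in[n]}p_ih_{ij}^2\le\frac1d\quad(j\in[N]).
\end{equation}

The solver keeps a growing list $\Fcal$ of pairs $(w,\rb)$, where $w>0$ is a weight and $\rb$ is a
rescaled constraint vector. It also keeps a vector $\gt\in\mathbb{R}^d$. These determine
\[
\Hb=\sum_{(w,\rb)\in\Fcal}w\,\rb\rb^\ts,\qquad \gb=\sum_{(w,\rb)\in\Fcal}w\,\rb,\qquad
\thb=\eta\Pb^\ts\gt,\qquad \ub=\exp(\thb),
\]
which always denote current values. An index $i\in\Ical$ is \emph{deficient} if
$\ab_i^\ts\zb(\ub)<\|\ab_i\|_{\Hb^{-1}}$. Let $\Bb_j\in\mathbb{R}^d$ be the $j$-th row of $\Bb$, and
let $\lambda_j=\|\Bb_j\|_{\Gb^{-1}}^2\in(0,1]$ be its leverage score, so that $\sum_j\lambda_j=d$.
The routine \textsc{Monitor}, given in Section~\ref{sec:monitor}, returns a subset of $[n]$.

\begin{algorithm}[ht]
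\caption{Multiplicative weights solver}\label{alg:solver}
\begin{algorithmic}
\State \textbf{Input:} a centered state $(\zbar,\gamma,\Bb)$.
\State \textbf{Initialize:}
$\Fcal\gets\{(\lambda_j,\ \Lambda^{-2}\lambda_j^{-1/2}\Bb_j):j\in[N]\}$; $\gt\gets\zero$; watch
list $\Scal\gets\Acal$.
\State While fewer than $T$ points have been recorded, call \textsc{Block}$(0)$.
\State \textbf{Output:} the list $\Fcal$ and the average $\zhat$ of the $T$ recorded points.
\Statex
\State \textsc{Block}$(\ell)$:
\State 1. Save the current values of $\gt$ and $\ub$ as $\gt^{\rm in}$ and $\ub^{\rm in}$.
\State 2. While $\dist(\ub,\ub^{\rm in})\le D_\ell/4$ and fewer than $T$ points have been recorded,
call \textsc{Block}$(\ell+1)$ if $\ell<4$, and \textsc{Step} if $\ell=4$.
\State 3. Set $\gt\gets(\gt+\gt^{\rm in})/2$.
\Statex
\State \textsc{Step}:
\State (a) Let $\zb=\zb(\ub)$. Draw a multiset $\Zcal$ of $q$ independent indices from
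$(p_i)_{i\in[n]}$. If none is deficient, call the step \emph{clean} and add
\textsc{Monitor}$(\ub)$ to $\Scal$.
\State (b) If some $i\in\Zcal\cup\Scal$ is deficient, make a \emph{correction}: for one such $i$,
form the pair $(\Delta,\ \ab_i/\|\ab_i\|_{\Hb^{-1}})$. Otherwise \emph{record} $\zb$, and form the
pair $(\Delta/2,\ \ab_0/\ab_0^\ts\zb)$ and the $q$ pairs $(\Delta/(2q),\ \ab_i/\ab_i^\ts\zb)$,
$i\in\Zcal$.
\State (c) Append the new pairs to $\Fcal$, and add their weighted sum $\sum w\rb$ to $\gt$.
\State (d) If this step completed a group of $T/K$ consecutive recorded points, let $\zb'$ be the
average of the group. Using eqn.~\eqref{eq:JL}, compute $\hat\sigma_i$ with
$\frac12\|\ab_i\|_{\Hb^{-1}}\le\hat\sigma_i\le\|\ab_i\|_{\Hb^{-1}}$ for all $i\in[n]$. Add to $\Scal$
every $i$ with $\ab_i^\ts\zb'<\hat\sigma_i$.
\end{algorithmic}
\end{algorithm}

Line 3 of \textsc{Block} takes back half of the movement of the block, and leaves $\Fcal$ and the
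recorded points unchanged. It turns movement into a decrease of the potential
\[
F(\gt)=\|\exp(\eta\Pb^\ts\gt)\|_1+\eta\,\gt^\ts\zb(\zero).
\]
Indeed, averaging $\gt$ with $\gt^{\rm in}$ replaces $u_j$ by $(u_ju_j^{\rm in})^{1/2}$, so
\begin{equation}\label{eq:mid}
F\Big(\frac{\gt+\gt^{\rm in}}2\Big)-F(\gt^{\rm in})
=\frac12\big(F(\gt)-F(\gt^{\rm in})\big)-\frac12\dist(\ub,\ub^{\rm in})^2 .
\end{equation}
Let $S$ be the sum, over all completed blocks of all depths $\ell$, of the value of
$\dist(\ub,\ub^{\rm in})^2$ just before line 3. The next lemma holds for all outcomes of the random
choices and all answers of \textsc{Monitor}.

\begin{lemma}\label{lem:potential}
Algorithm~\ref{alg:solver} makes at most $2T$ steps. At all times, $\|\rb\|_{\Hb^{-1}}\le1$ for
every $(w,\rb)\in\Fcal$, and
\begin{equation}\label{eq:invariants}
\|\ub\|_1\le U,\qquad S\le U,\qquad \gb\cle161W\eb,\qquad \Hb\preccurlyeq\Gamma^2\Gb .
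\end{equation}
\end{lemma}

\begin{proof}
Initially $\Hb=\Lambda^{-4}\Gb$, and the initial pairs have $\|\rb\|_{\Hb^{-1}}=1$. By the definition
of deficiency, and since $0\in\Scal$, the pairs formed in one step satisfy
\begin{equation}\label{eq:newpairs}
\textstyle\sum w=\Delta,\qquad \|\rb\|_{\Hb^{-1}}\le1,\qquad \rb^\ts\zb(\ub)\le1
\end{equation}
when they are formed. As $\Hb$ only grows, the bound on $\|\rb\|_{\Hb^{-1}}$ persists.

For the rest we use induction. Suppose that at most $2T$ steps have been made so far, and that each
of them increased $F$ by at most $2\eta\Delta$. We derive eqn.~\eqref{eq:invariants}, and then show
that the supposition survives one more step.

The completion of a block halves all the changes to $\gt$ made inside it. Each step lies in five
blocks. Hence
\begin{equation}\label{eq:gtilde}
\gt=\sum\alpha\,w\,\rb\qquad\text{with coefficients }\alpha\in[1/32,1],
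\end{equation}
where the sum is over the non-initial pairs. Likewise, by eqn.~\eqref{eq:mid}, the completion of a
block halves all the changes to $F$ made inside it and adds the term
$-\frac12\dist(\ub,\ub^{\rm in})^2$. This term is later halved at most four times. Since
$F(\zero)=N\le\Gamma$ and $T\Delta=W$,
\begin{equation}\label{eq:F}
F(\gt)\le\Gamma+4\eta W-S/32 .
\end{equation}
If $\eb^\ts\zb'=1$, then $\zb'=\zb(\zero)+\Pb\Bb\zb'$, so
$\eta\gt^\ts\zb'=\thb^\ts\Bb\zb'+F(\gt)-\|\ub\|_1$. Such points $\zb'$ span $\mathbb{R}^d$, and
therefore
\begin{equation}\label{eq:identity}
\eta\gt=\Bb^\ts\thb+\big(F(\gt)-\|\ub\|_1\big)\eb .
\end{equation}

\noindent\textbf{Bounding $\|\ub\|_1$ and $S$.}
Let $\vb=\Bb\zbar$. Its entries are positive, and their sum is at most $\Gamma$ by
eqn.~\eqref{eq:C1}. The maximum of $\theta v_j-e^\theta/2$ over $\theta$ is $v_j\log(2v_j)-v_j$, so
$\theta_jv_j\le u_j/2+v_j\log U$. Take the inner product of eqn.~\eqref{eq:identity} with $\zbar$.
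Since $\gt^\ts\zbar\ge0$, we get $\|\ub\|_1/2\le F(\gt)+\Gamma\log U$. By eqns.~\eqref{eq:F}
and~\eqref{eq:slack},
\[
\|\ub\|_1/2+S/32\le5\eta W .
\]
Both bounds follow, because $160\eta W\le U$.

\noindent\textbf{Bounding $\gb$.}
We now know that $\theta_j\le\log U$ for all $j$, so
$\Bb^\ts\thb\cle(\log U)\Bb^\ts\one\cle(\Gamma\log U)\eb$. Eqns.~\eqref{eq:identity},
\eqref{eq:F}, and~\eqref{eq:slack} give $\gt\cle5W\eb$. The initial pairs contribute
$\Lambda^{-2}\sum_j\lambda_j^{1/2}\Bb_j\cle\Lambda^{-2}\Gamma\eb=W\eb$ to $\gb$. By
eqn.~\eqref{eq:gtilde}, $\gb\cle W\eb+32\gt\cle161W\eb$.

\noindent\textbf{Bounding $\Hb$.}
The initial pairs have $\|\rb\|_{\Gb^{-1}}=\Lambda^{-2}$ and total weight $d$. All other pairs have
$\|\rb\|_{\Gb^{-1}}\le\rb^\ts\zbar$ by eqn.~\eqref{eq:C2}. Thus
$\sum_\Fcal w\|\rb\|_{\Gb^{-1}}\le d+\gb^\ts\zbar\le162W\le\Gamma$. For any $\zb'\in\mathbb{R}^d$, two
applications of the Cauchy--Schwarz inequality give
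\[
\|\zb'\|_\Hb^2=\sum_\Fcal w(\rb^\ts\zb')^2
\le\|\zb'\|_\Hb\|\zb'\|_\Gb\sum_\Fcal w\|\rb\|_{\Hb^{-1}}\|\rb\|_{\Gb^{-1}}
\le\Gamma\|\zb'\|_\Hb\|\zb'\|_\Gb .
\]

\noindent\textbf{The next step.}
Each correction multiplies $\det\Hb$ by $1+\Delta$. Since $\Hb$ started at $\Lambda^{-4}\Gb$, its
determinant has grown by a factor of at most $(\Gamma\Lambda^2)^{2d}=U^{2d}$. So there have been at
most $4d\log U/\Delta\le T/2$ corrections. Another step is made only if fewer than $T$ points have
been recorded, and then the number of steps stays below $2T$.

This step adds $\xib=\eta\Pb^\ts\sum w\rb$ to $\thb$, the sum being over the new pairs. We have
$\|\Pb^\ts\rb\|_2\le\|\rb\|_{\Gb^{-1}}\le\Gamma\|\rb\|_{\Hb^{-1}}\le\Gamma$, so
$\|\xib\|_\infty\le\eta\Delta\Gamma\le1$. Since $e^\xi\le1+\xi+\xi^2$ for $|\xi|\le1$, the increase in
$F$ is at most
\[
\eta\sum w\,\rb^\ts\zb(\ub)+\sum_ju_j\xi_j^2\le\eta\Delta+U(\eta\Delta\Gamma)^2\le2\eta\Delta,
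\]
by eqns.~\eqref{eq:newpairs} and~\eqref{eq:slack}. This completes the induction.
\end{proof}

Every block contains a step, so the algorithm terminates. The bound on $S$ has the following
consequence for its trajectory.

\begin{lemma}\label{lem:movement}
For each $\ell\in\{0,\dots,4\}$, the sequence of vectors $\ub$ at which steps begin can be split
into at most $17M^{2+\ell}$ consecutive intervals, each of Hellinger diameter at most $D_\ell$.
\end{lemma}

\begin{proof}
Take the blocks of depth $\ell$ as the intervals. By the test in line 2 and the triangle inequality,
a step inside such a block begins within distance $\sum_{k\ge\ell}D_k/4\le D_\ell/2$ of the block's
$\ub^{\rm in}$; here we used $M\ge4$. Every block of depth $\ell$, except possibly the last, adds
more than $D_\ell^2/16$ to $S$. Since $S\le U\le M^5$, there are at most $1+16M^{2+\ell}$ of them.
\end{proof}

\section{Detecting Large Violations}\label{sec:monitor}

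We now construct \textsc{Monitor}. It must find every constraint that is violated by more than
$K\bar s_i$. It is called up to $2T$ times, so most calls can read only a tiny part of the input.
The sensitivity of a constraint near $\vb\ge\zero$ is measured by
\[
\rho_i(\vb)=\sum_jh_{ij}^2v_j=\|\diag(\sqrt\vb)\Pb^\ts\ab_i\|_2^2/\bar s_i^2 .
\]
If $\|\vb\|_1\le U$, then eqn.~\eqref{eq:h} gives
\begin{equation}\label{eq:rho}
\rho_i(\vb)\le U\le M^5,\qquad\qquad \sum_{i\in[n]}p_i\rho_i(\vb)\le U/d=\Lambda^5 .
\end{equation}
Let $\xib=\sqrt\ub-\sqrt\vb$, so that $u_j-v_j=2\sqrt{v_j}\,\xi_j+\xi_j^2$. By the Cauchy--Schwarz
inequality,
\begin{equation}\label{eq:change}
\frac{|\ab_i^\ts\zb(\ub)-\ab_i^\ts\zb(\vb)|}{\bar s_i}=|\hb_i^\ts(\ub-\vb)|
\le2\sqrt{\rho_i(\vb)}\,\|\xib\|_2+\sum_j|h_{ij}|\,\xi_j^2 .
\end{equation}
We control the first term by checking sensitive constraints more often, and the second by indexing
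the large entries of the $\hb_i$. For each depth $k\in\{0,\dots,4\}$, the routine stores a reference
point $\vb^k$, the set $\Ccal_k$ of constraints checked there, and the sensitive ones
$\Ecal_k\subseteq\Ccal_k$.

\begin{algorithm}[ht]
\caption{\textsc{Monitor}}\label{alg:monitor}
\begin{algorithmic}
\State \textbf{Initialize} (once per run of Algorithm~\ref{alg:solver})\textbf{:} draw
$\boldsymbol\Phi$ as in Lemma~\ref{lem:hh} and form $\boldsymbol\Phi\Pb^\ts$. For each $i\in[n]$,
decode $\boldsymbol\Phi\hb_i=(\boldsymbol\Phi\Pb^\ts)\ab_i/\bar s_i$, and put $i$ on the list
$\Lcal_j$ for every $j$ returned.
\State \textbf{Input:} a query $\ub$.
\State Let $\ell$ be the least depth with $\dist(\ub,\vb^\ell)>D_\ell$; on the first query let
$\ell=0$. If there is no such depth, return the empty set.
\For{$k=\ell,\dots,4$}
\State (a) Set $\vb^k\gets\ub$, and rebuild $\Ccal_k$ by the rule
\[
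\Ccal_0=[n],\qquad
\Ccal_1=\Ecal_0\cup\bigcup\Big\{\Lcal_j:\big(\sqrt{v^1_j}-\sqrt{v^0_j}\,\big)^2>M\Big\},\qquad
\Ccal_k=\Ecal_{k-1}\ \ (k\ge2).
\]
\State (b) Report every $i\in\Ccal_k$ with $\ab_i^\ts\zb(\ub)<0$.
\State (c) Estimate $\rho_i(\ub)$ for $i\in\Ccal_k$ by eqn.~\eqref{eq:JL}. Let $\Ecal_k$ consist of
those $i\in\Ccal_k$ whose estimate exceeds $M^{k+1}/2$.
\EndFor
\State \textbf{Output:} the reported indices.
\end{algorithmic}
\end{algorithm}

\begin{lemma}\label{lem:monitor}
The following hold w.h.p.\ in a run of Algorithm~\ref{alg:solver}. After each call
\textsc{Monitor}$(\ub)$, every $i\in[n]$ that has never been reported satisfies
$\ab_i^\ts\zb(\ub)\ge-K\bar s_i$. The total time spent in Algorithm~\ref{alg:monitor} is
$\Ot(M^2\nu+Td^2)$.
\end{lemma}

\begin{proof}
The vectors $\hb_i$ are fixed before $\boldsymbol\Phi$ is drawn, and line (c) uses a fresh
projection each time. So, although the queries are adaptive, w.h.p.\ we have at all times
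\begin{align}
\{i:|h_{ij}|\ge1/M\}&\subseteq\Lcal_j\subseteq\{i:|h_{ij}|\ge1/(2M)\},\label{eq:lists}\\
\{i\in\Ccal_k:\rho_i(\vb^k)>M^{k+1}\}&\subseteq\Ecal_k\subseteq\{i:\rho_i(\vb^k)>M^{k+1}/3\}.
\label{eq:sets}
\end{align}

\noindent\textbf{Bounding the violation.}
After a call, $\dist(\ub,\vb^k)\le D_k$ for all $k$. Whenever one depth is rebuilt, so are all
greater depths. Hence the rule in line (a) holds for the current sets and reference points, and
$\dist(\vb^1,\vb^0)\le D_0$.

Let $i$ be an index that has never been reported, and let $k$ be the greatest depth with
$i\in\Ccal_k$. Then $\ab_i^\ts\zb(\vb^k)\ge0$. Moreover $\rho_i(\vb^k)\le M^{k+1}$. For $k<4$ this
follows from eqn.~\eqref{eq:sets}, because $i\notin\Ecal_k$, and for $k=4$ it follows from
eqn.~\eqref{eq:rho}. Apply eqn.~\eqref{eq:change} with $\vb=\vb^k$. The first term is at most
$2M^{(k+1)/2}D_k=2M^2$. If $k\ge1$, the second term is at most $D_k^2\le M^2$.

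If $k=0$, we split the second term. The coordinates $j$ with $i\notin\Lcal_j$ contribute at most
$D_0^2/M=M^2$, by eqn.~\eqref{eq:lists}. For the others, write $\xib=\xib'+\xib''$ with
$\xib'=\sqrt{\vb^1}-\sqrt{\vb^0}$ and $\xib''=\sqrt\ub-\sqrt{\vb^1}$. Since $i\notin\Ccal_1$, we have
$|\xi_j'|\le\sqrt M$ whenever $i\in\Lcal_j$. Therefore
\[
\sum_{j:\,i\in\Lcal_j}|h_{ij}|\xi_j^2
\le2\sqrt M\sum_j|h_{ij}||\xi_j'|+2\|\xib''\|_2^2
\le2\sqrt M\,D_0+2D_1^2=4M^2 .
\]
In every case the right-hand side of eqn.~\eqref{eq:change} is at most $7M^2=K$.

\noindent\textbf{Bounding the time.}
Forming $\Pb$ and $\boldsymbol\Phi\Pb^\ts$ costs $\Ot(d^3)$. Sketching and decoding $\hb_i$ costs
$\Ot(M^2\nnz(\ab_i))$, for a total of $\Ot(M^2\nu)$.

By Markov's inequality, eqns.~\eqref{eq:rho} and~\eqref{eq:sets} give
$p(\Ecal_k)\le3\Lambda^5/M^{k+1}$, and eqns.~\eqref{eq:h} and~\eqref{eq:lists} give
$p(\Lcal_j)\le4M^2/d$. The union in $\Ccal_1$ involves at most $D_0^2/M=M^2$ lists, whose masses add
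up to at most $4M^4/d=\Ot(1/M)$. Thus rebuilding depth $k$ costs $\Ot(\nu/M^k+d^2)$.

Suppose that a query other than the first selects the depth $\ell$. Then it is more than $D_\ell$
away from the query at which depth $\ell$ was last rebuilt, so the two lie in different intervals of
Lemma~\ref{lem:movement}. Each interval therefore contains at most one query that selects $\ell$. It
follows that depth $k$ is rebuilt at most $\sum_{\ell\le k}17M^{2+\ell}=\Ocal(M^{2+k})$ times. We
multiply by $\Ot(\nu/M^k)$, sum over the five depths, and add $\Ot(d^2)$ for each of the at most
$2T$ queries to get the stated bound.
\end{proof}

\section{The Infeasible IPM Algorithm}\label{sec:ipm}

In this section, $\Fcal$, $\Hb$, and $\gb$ denote the values at the end of
Algorithm~\ref{alg:solver}, unless a step is specified. The next iterate and its slacks are
\[
\zb^+=(\zbar+\zhat)/2,\qquad s_i^+=\ab_i^\ts\zb^+\quad(i\in\Ical),
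\]
where $\ab_0$ still refers to the old level. We will extend $\zb^+$ to a centered state at a higher
level. First we show that the watch list stays small. Let $\Dcal$ be the set of all $i\in[n]$ that
are deficient at the beginning of at least one clean step.

\begin{lemma}\label{lem:watch}
W.h.p., $p(\Dcal)\le2/(dT)$ and $\Scal\cap[n]\subseteq\Dcal$.
\end{lemma}

\begin{proof}
If the deficient indices in $[n]$ have mass greater than $1/(dT^2)$ at the beginning of a step, then
the step is clean with probability at most $e^{-q/(dT^2)}=e^{-\Lambda}$. There are at most $2T$
steps, which gives the first claim.

An index reported by \textsc{Monitor} is violated at a clean step, so it lies in $\Dcal$. Now let
$i\in[n]\setminus\Dcal$. Points are recorded only in clean steps, and $\|\ab_i\|_{\Hb^{-1}}$ never
increases. Hence each point $\zb$ of a group satisfies $\ab_i^\ts\zb\ge\hat\sigma_i$, where
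$\hat\sigma_i$ is the estimate made at the end of that group. So line (d) never adds $i$ to $\Scal$.
\end{proof}

The next lemma shows that $\zb^+$ is well inside the feasible region, and that it covers a constant
fraction of the way from the level to the optimum.

\begin{lemma}\label{lem:iterate}
W.h.p.,
\begin{align}
\|\ab_i\|_{\Hb^{-1}}&\le8s_i^+\quad\text{for all }i\in\Ical,\label{eq:new1}\\
\sum_{i\in[n]}p_i\,\ab_i\ab_i^\ts/(s_i^+)^2&\preccurlyeq\Hb/d,\label{eq:new2}\\
\ab_0&\cle644\,s_0^+\,\eb.\label{eq:new3}
\end{align}
\end{lemma}

\begin{proof}
Let $\zb^1,\dots,\zb^T$ be the recorded points, and let $\sigma_i=\|\ab_i\|_{\Hb^{-1}}>0$. Note that
$s_i^+\ge\ab_i^\ts\zhat/2$ for all $i\in\Ical$.

\noindent\textbf{Proof of eqn.~\eqref{eq:new1}.}
No index on the watch list is deficient when a point is recorded. For $i\in\Acal$ this gives
$\ab_i^\ts\zhat\ge\sigma_i$, which suffices. Let $i\in[n]$. Every step that records a point calls
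\textsc{Monitor} first. At that moment $i$ is either on the watch list or has never been reported,
so Lemma~\ref{lem:monitor} gives
\[
\ab_i^\ts\zb^\tau\ge-K\bar s_i\qquad\text{for all }\tau\in[T].
\]
If $i$ fails the test in line (d) for some group, then it is on the watch list during all later
groups, and it passes their tests as in the proof of Lemma~\ref{lem:watch}. So at least $K-1$ of the
$K$ group averages $\zb'$ satisfy $\ab_i^\ts\zb'\ge\hat\sigma_i\ge\sigma_i/2$. Consequently
\[
\ab_i^\ts\zhat\ge\frac{K-1}{K}\cdot\frac{\sigma_i}2-\frac1K\cdot K\bar s_i\ge\frac{\sigma_i}4-\bar s_i,
\]
and $s_i^+=(\bar s_i+\ab_i^\ts\zhat)/2\ge\sigma_i/8$.

\noindent\textbf{Proof of eqn.~\eqref{eq:new2}.}
Consider any step, and let $\zb$ and $\Hb'\preccurlyeq\Hb$ be the point and the matrix at its
beginning. For $i\in[n]$, put $\rb_i=\zero$ if $i$ is deficient and $\rb_i=\ab_i/\ab_i^\ts\zb$
otherwise. These vectors are fixed before $\Zcal$ is drawn, and the entries of
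$\Hb'^{-1/2}\rb_i\rb_i^\ts\Hb'^{-1/2}$ lie in $[-1,1]$. Since $q\ge\Lambda d^2W^2$, Hoeffding's
inequality shows that w.h.p.\ the sample mean of each entry is within $1/(dW)$ of its expectation.
The error then has spectral norm at most $1/W$, so in every step
\[
\frac1q\sum_{i\in\Zcal}\rb_i\rb_i^\ts\succcurlyeq\sum_{i\in[n]}p_i\rb_i\rb_i^\ts-\frac{\Hb}{W}.
\]
A step that records a point adds at least $\Delta/2$ times the left-hand side to the matrix. We sum
over these $T$ steps, keep only the indices outside $\Dcal$, and use the convexity of $x^{-2}$ on
$x>0$:
\[
\Hb\succcurlyeq\frac\Delta2\sum_{\tau=1}^T\sum_{i\in[n]\setminus\Dcal}
\frac{p_i\ab_i\ab_i^\ts}{(\ab_i^\ts\zb^\tau)^2}-\frac\Hb2
\succcurlyeq\frac W8\sum_{i\in[n]\setminus\Dcal}\frac{p_i\ab_i\ab_i^\ts}{(s_i^+)^2}-\frac\Hb2 .
\]
Thus the indices outside $\Dcal$ contribute at most $12\Hb/W$ to eqn.~\eqref{eq:new2}. By
eqn.~\eqref{eq:new1} and Lemma~\ref{lem:watch}, those in $\Dcal$ contribute at most
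$64p(\Dcal)\Hb\preccurlyeq\Hb/W$. Finally, $13/W\le1/d$.

\noindent\textbf{Proof of eqn.~\eqref{eq:new3}.}
The pairs $(\Delta/2,\ \ab_0/\ab_0^\ts\zb^\tau)$ contribute $\beta\ab_0$ to $\gb$, where by convexity
\[
\beta=\frac\Delta2\sum_{\tau=1}^T\frac1{\ab_0^\ts\zb^\tau}\ge\frac W{2\ab_0^\ts\zhat}\ge\frac W{4s_0^+}.
\]
The claim follows from $\beta\ab_0\cle\gb\cle161W\eb$.
\end{proof}

\noindent\textbf{Construction of $\Bb^+$.}
The list $\Fcal$ is too long to serve as the next preconditioner, so we sample from it. Its total
weight $\omega$ lies between $W$ and $d+2W\le3W$. Draw $N^+=\lceil\Lambda\omega\rceil\le\Gamma$ pairs
independently, choosing $(w,\rb)$ with probability $w/\omega$. Let the sampled vectors $\rb$ be the
rows of $\Bb^+$. The next level is $\gamma^+=\gamma+s_0^+/2$.

\begin{lemma}\label{lem:recenter}
W.h.p., $(\zb^+,\gamma^+,\Bb^+)$ is a centered state.
\end{lemma}

\begin{proof}
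Let $\lambda=N^+/\omega\in[\Lambda,2\Lambda]$ and $\Gb^+=(\Bb^+)^\ts\Bb^+$. Then
$\mathbb{E}\,\Gb^+=\lambda\Hb$, and every sampled vector has $\|\rb\|_{\Hb^{-1}}\le1$. By the matrix
Chernoff bound, $\Gb^+\succcurlyeq\frac\Lambda2\Hb$ w.h.p. So $\Bb^+$ has rank $d$, and
eqn.~\eqref{eq:new2} implies eqn.~\eqref{eq:C3} for the new state.

Eqn.~\eqref{eq:new1} shows that all $s_i^+$ are positive and, as $\Lambda\ge512$, that
$\|\ab_i\|_{(\Gb^+)^{-1}}\le s_i^+/2$ for all $i\in\Ical$. For $i\in\Acal$, its proof gave
$\|\ab_i\|_{\Hb^{-1}}\le2s_i^+$, and hence $\|\ab_i\|_{(\Gb^+)^{-1}}\le s_i^+/8$. Raising the level
changes only $\ab_0$. It becomes $\ab_0-\frac12s_0^+\eb$, whose slack is $s_0^+/2$. Since $\eb$ is an
auxiliary vector with slack $1$, the new vector has norm at most $s_0^+/8+s_0^+/16\le s_0^+/2$. This
proves eqn.~\eqref{eq:C2}.

It remains to prove eqn.~\eqref{eq:C1}. Let $\xib=(\Bb^+)^\ts\one-\lambda\gb$, which has mean zero.
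Fix a vector $\rb$ of the list, and let $\rb'$ be one sample. The variable $X=\rb^\ts\Hb^{-1}\rb'$
satisfies $|X|\le1$ and $\mathbb{E}X^2=\|\rb\|_{\Hb^{-1}}^2/\omega\le1/\omega$. By Bernstein's
inequality and a union bound, w.h.p.\ $\rb^\ts\Hb^{-1}\xib\le\lambda$ for all $(w,\rb)\in\Fcal$. In
that case
\[
\xib=\Hb\Hb^{-1}\xib=\sum_\Fcal w\,(\rb^\ts\Hb^{-1}\xib)\,\rb\cle\lambda\gb .
\]
Therefore $(\Bb^+)^\ts\one\cle2\lambda\gb\cle644\Lambda W\eb\cle\Gamma\eb$, and this remains true at
the higher level.
\end{proof}

We can now state the full algorithm. Its iterates are interior for the penalized dual, but need not
be feasible for eqn.~\eqref{eq:dual}. The starting state is explicit. It is verified in
Appendix~\ref{app:convergence}, where we also complete the proof of Theorem~\ref{thm:main}.

\begin{algorithm}[ht]
\caption{Infeasible IPM}\label{alg:ipm}
\begin{algorithmic}
\State \textbf{Input:} $\Ab$, $\bb$, $\cb$, the bound $R$, and the tolerance $\epsilon$.
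\State \textbf{Initialize:} $k_{\max}\gets1+\lceil1288\log(11000\,nd^2R^3/\epsilon)\rceil$;
$\delta\gets1/(10k_{\max})$; the state of Lemma~\ref{lem:start}.
\For{$k=1,\dots,k_{\max}$}
\State (a) Run Algorithm~\ref{alg:solver} on $(\zbar,\gamma,\Bb)$ to get $\Fcal$ and $\zhat$.
\State (b) Set $\zb^+\gets(\zbar+\zhat)/2$, and compute the certificate $(\pi_i)_{i\in\Ical}$ of
eqn.~\eqref{eq:new3}.
\State (c) Sample $\Bb^+$, compute its certificate, and set
$(\zbar,\gamma,\Bb)\gets(\zb^+,\gamma^+,\Bb^+)$.
\EndFor
\State \textbf{Output:} the first $m$ coordinates $\yb$ of $\zbar$, and $x_i=\pi_i/(1+\pi_0)$,
$s_i=\ab_i^\ts\zbar$ for $i\in[n]$.
\end{algorithmic}
\end{algorithm}

\medskip\noindent\textbf{Running time.}
Consider one iteration. Each of the at most $2T$ steps of Algorithm~\ref{alg:solver} spends
$\Ot(qd^2)$ time on computing $\zb(\ub)$ and $\Hb^{-1}$, testing the indices in $\Zcal\cup\Acal$, and
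updating $\Hb$. The total is $\Ot(Tqd^2)=\Ot(d^{15})$, which also covers the work in \textsc{Block}.
Given $\Hb^{-1}$, testing an ordinary index $i$ costs $\Ocal(d\nnz(\ab_i))$. By
Lemma~\ref{lem:watch}, the rest of the watch list costs $\Ocal(Td\,p(\Dcal)\nu)=\Ocal(\nu)$ over all
steps. The $K$ group tests cost $\Ot(K(\nu+d^3))$, and \textsc{Monitor} costs $\Ot(M^2\nu+Td^2)$ by
Lemma~\ref{lem:monitor}.

The certificate of $\gb\cle161W\eb$ is computed once, at the end of Algorithm~\ref{alg:solver}, by
following the proof of Lemma~\ref{lem:potential}. It combines the certificate of
eqn.~\eqref{eq:C1} with multiples of $\eb$, of the rows of $\Bb$, and of the vectors in $\Fcal$.
Each of these vectors is a known non-negative combination of at most two of the $\ab_i$. The
certificates in lines (b) and (c) of Algorithm~\ref{alg:ipm} are obtained from it in the same way.
Since $|\Fcal|=\Ocal(Tq)$, these two lines take $\Ot(\nu+Tqd^2)$ time. As $K=7M^2=\Ot(m^{2/5})$, one
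iteration w.h.p.\ takes time
\begin{equation}\label{eq:time}
\Ot\big(m^{2/5}\nnz(\Ab)+m^{15}\big).
\end{equation}

\section{Extensions}\label{sec:extensions}

We add three remarks. First, the algorithm solves eqns.~\eqref{eq:primal} and~\eqref{eq:dual}
together, so it applies equally to tall LPs with few variables and many inequalities. An example is
$\ell_\infty$ regression with a matrix $\mathbf{C}\in\mathbb{R}^{n\times m}$, which asks for the
least $\tau$ such that $-\tau\one\le\mathbf{C}\mathbf{w}-\vb\le\tau\one$ for some $\mathbf{w}$. This
has the form of eqn.~\eqref{eq:dual}, and every primal feasible point has $\|\xb\|_1=1$. Suppose
that $R\ge1$ bounds the entries of the data and of an optimal $(\mathbf{w},\tau)$. Then
Theorem~\ref{thm:main} gives a vector $\mathbf{w}$ with additive error at most $2\epsilon$ in time
$\Ot((m^{2/5}(\nnz(\mathbf{C})+n)+m^{15})L)$.

Second, the failure probability can be lowered to any $\delta_0\le0.1$ by taking
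$\delta=\delta_0/k_{\max}$. This adds $\Ocal(\log(1/\delta_0))$ to $\Lambda$.

Third, the exponent $2/5$ can be explained informally as a balance of three costs, each measured in
passes over the input. Tolerating violations of size $K$ requires $K$ group tests. Indexing the
entries of size at least $1/M$ costs $M^2$ passes. An entry below that threshold can cause a
violation of size $K$ once its coordinate moves by $KM$, and the potential allows about $m/(KM)$ such
moves, each of which forces a pass. The three costs agree when $M=m^{1/5}$ and $K=m^{2/5}$. We do
not claim that this exponent is optimal.

\section{Conclusions}

We showed that a wide LP can be solved to high accuracy, from an infeasible start, in
$\Ot(m^{2/5}\nnz(\Ab)+m^{15})$ time per digit. The gain over the factor $\sqrt m$ comes from moving
most of the work onto samples, and from using sketches to decide which constraints must be read
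again. Two questions remain. One is whether the additive term can be brought near the $m^3$
of~\cite{CLAD20}, which a practical implementation would require. The other is whether the factor
$m^{2/5}$ can be removed altogether, giving $\Ot(\nnz(\Ab)+\mathrm{poly}(m))$ time per digit.

\appendix

\section{The Heavy-Hitter Sketch}\label{app:hh}

\begin{proof}[Proof of Lemma~\ref{lem:hh}]
Label the coordinates by distinct strings of $\beta=\lceil\log_2N\rceil$ bits. Independently give
each coordinate a random sign and a random bucket out of $Q=8M^2\beta$. For each bucket and each bit
position, measure the signed sum of the coordinates in the bucket whose label has a one in that
position.

Let $|h_j|\ge1/M$. In each of the $\beta$ measurements of the bucket of $j$, the contribution of the
other coordinates has second moment at most $1/Q$. By Chebyshev's inequality and a union bound, with
probability at least $1/2$ all these contributions are below $1/(2M)$ in absolute value. Comparing
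the absolute values of the measurements with $1/(2M)$ then reveals the label of $j$. We repeat this
$\Lambda$ times and read one label from every bucket. W.h.p.\ the resulting $\Lambda Q$ candidates
include every such $j$.

To filter the candidates, take $\Lambda$ further independent signed hashings into $64M^2$ buckets,
and measure the bucket sums. The sum in the bucket of $j$, multiplied by the sign of $j$, is within
$1/(4M)$ of $h_j$ with probability at least $3/4$. By Hoeffding's inequality, w.h.p.\ the median of
the $\Lambda$ estimates has this accuracy for all $j$. The decoder returns the candidates whose
median is at least $3/(4M)$ in absolute value.
\end{proof}

\section{Convergence Analysis of Algorithm~\ref{alg:ipm}}\label{app:convergence}

\subsection{The starting state}

\begin{lemma}\label{lem:start}
Let $\zbar=(\zero,t_0,1)$ and $\gamma=-4Rt_0$. Let the $2m+2$ rows of $\Bb$ be the coefficient
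vectors of $2\pm y_j/R$ for $j\in[m]$, of $4d\,t/t_0$, and of $4d\,(2-t/t_0)$. Then
$(\zbar,\gamma,\Bb)$ is a centered state.
\end{lemma}

\begin{proof}
The rows are positive multiples of auxiliary vectors, and they span $\mathbb{R}^d$. Their sum is
$(4m+8d)\eb$, which gives eqn.~\eqref{eq:C1}.

Recall that $\|\ab\|_{\Gb^{-1}}$ is the maximum of $|\ab^\ts\vb|$ over $\|\Bb\vb\|_2\le1$. Let
$\vb=(\yb,t,\tau)$ be such a vector. Every entry of $\Bb\vb$ is at most $1$ in absolute value, so
\[
\|\yb\|_\infty\le R,\qquad |t|\le t_0/(4d),\qquad |\tau|\le1/(4d).
\]
For $i\in[n]$ we have $\bar s_i=t_0+c_i\ge t_0/2$. Since $t_0/(4d)=dR^2$,
\[
|\ab_i^\ts\vb|\le mR^2+\frac{t_0}{4d}+\frac R{4d}\le\frac{t_0}{2d}\le\frac{\bar s_i}d .
\]
This gives eqn.~\eqref{eq:C2} for the ordinary constraints. It also gives
$\ab_i\ab_i^\ts/\bar s_i^2\preccurlyeq\Gb/d^2$, and hence eqn.~\eqref{eq:C3}.

It remains to check eqn.~\eqref{eq:C2} for the auxiliary constraints. Each row of $\Bb$ has
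$\|\Bb_j\|_{\Gb^{-1}}\le1\le\Bb_j^\ts\zbar$. Also $|\eb^\ts\vb|\le1=\eb^\ts\zbar$. Finally,
$\ab_0=(\bb,-2R,4Rt_0)$ has slack $2Rt_0$, and $|\ab_0^\ts\vb|\le mR^2+6Rt_0/(4d)\le2Rt_0$.
\end{proof}

\subsection{Number of iterations and proof of Theorem~\ref{thm:main}}

By Lemmas~\ref{lem:start} and~\ref{lem:recenter} and a union bound, with probability at least
$1-k_{\max}\delta=0.9$ all states are centered, and Lemma~\ref{lem:iterate} and
eqn.~\eqref{eq:time} hold in all iterations. We assume this event. Since $k_{\max}=\Ocal(L)$ and
$\Lambda=\Ocal(\log(nL))$, the running time is as claimed. It remains to bound the error of the
output.

\medskip\noindent\textbf{Bounding the gap.}
If $\zb=(\yb,t,1)$ is feasible, then $\bb^\ts\yb=(\xb^*)^\ts\Ab^\ts\yb\le\cb^\ts\xb^*+t\|\xb^*\|_1$.
Hence
\begin{equation}\label{eq:penalty}
\gamma\le\fb^\ts\zb\le\OPT-Rt .
\end{equation}
In particular every level is at most $\OPT$, so the point $(\yb^*,0,1)$ is always feasible.
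Evaluating eqn.~\eqref{eq:new3} at this point gives $\OPT-\gamma\le644s_0^+$, and therefore
\[
\OPT-\gamma^+\le\Big(1-\frac1{1288}\Big)(\OPT-\gamma).
\]
At the start, $\OPT-\gamma\le R^2+4Rt_0\le17d^2R^3$. From now on let $\gamma$ be the level used by
the solver in the last iteration, and let $\zb^+=(\yb,t,1)$ be the final iterate. By the choice of
$k_{\max}$,
\[
\epsilon':=644(\OPT-\gamma)\le\epsilon/n .
\]

\noindent\textbf{The dual solution.}
We have $\sbb>\zero$ and $\Ab^\ts\yb+\sbb-\cb=t\one$. Eqn.~\eqref{eq:penalty} gives
$0\le t\le\epsilon'$, so the dual residual has norm at most $\sqrt n\,\epsilon'\le\epsilon$. It also
gives $\bb^\ts\yb\ge\fb^\ts\zb^+\ge\gamma\ge\OPT-\epsilon$.

\medskip\noindent\textbf{The primal solution.}
The last certificate reads $644s_0^+\eb-\ab_0=\sum_{i\in\Ical}\pi_i\ab_i$ with all $\pi_i\ge0$, so
$\xb\ge\zero$. Move $\pi_0\ab_0$ to the left and divide by $1+\pi_0$ to get
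\begin{equation}\label{eq:final}
\bar\gamma\,\eb-\fb=\sum_{i\in[n]}x_i\ab_i+\sum_{i\in\Acal\setminus\{0\}}\frac{\pi_i}{1+\pi_0}\ab_i,
\qquad\text{where}\quad\bar\gamma=\gamma+\frac{644s_0^+}{1+\pi_0}.
\end{equation}
By eqn.~\eqref{eq:penalty}, $s_0^+\le\OPT-\gamma$, so
$\bar\gamma\le\gamma+\epsilon'\le\OPT+\epsilon'$. Evaluating eqn.~\eqref{eq:final} at $\zb^+$ yields
\[
\xb^\ts\sbb\le\bar\gamma-\fb^\ts\zb^+\le\bar\gamma-\gamma\le\epsilon .
\]
Next evaluate it at $(2R\,\mathrm{sign}(\bb-\Ab\xb),0,1)$, where the auxiliary terms are again
non-negative. This yields
\[
\cb^\ts\xb+2R\|\Ab\xb-\bb\|_1\le\bar\gamma\le\OPT+\epsilon',
\]
and in particular $\cb^\ts\xb\le\OPT+\epsilon$. On the other hand, $\cb\ge\Ab^\ts\yb^*$ implies
\[
\cb^\ts\xb\ge(\yb^*)^\ts\Ab\xb\ge\OPT-R\|\Ab\xb-\bb\|_1 .
\]
The last two displays give $\|\Ab\xb-\bb\|_2\le\|\Ab\xb-\bb\|_1\le\epsilon'/R\le\epsilon$. This
completes the proof of Theorem~\ref{thm:main}. \qed

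\end{document}
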